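# Almost global stability of the stratified rest state in the inviscid 2D Boussinesq system, and the sharp time scale in finite regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jurja and Widmayer proved that localized perturbations of size $\varepsilon$ of the stably stratified rest state on $\mathbb R^2$ stay small and decay for times $O(\varepsilon^{-2})$. We extend this time to $\exp(\varepsilon^{-1/12})$ for analytic data. For data that are small in a norm of finite regularity we extend it to order $\varepsilon^{-2}\log^2(1/\varepsilon)$, and we show by a nonlinear instability theorem that this order is optimal.

## 1. Introduction

We study $U=(u_1,u_2,\rho)$ solving
$$\partial_tu+u\cdot\nabla u+\nabla p=-\rho e_2,\qquad \partial_t\rho+u\cdot\nabla\rho=u_2,\qquad \operatorname{div}u=0 \tag{1.1}$$
on $\mathbb R^2$. All data $U_0$ are real and have divergence-free velocity.

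**Previous results.** Elgindi and Widmayer [EW] proved the sharp linear decay rate $t^{-1/2}$ and the lifespan $\varepsilon^{-4/3}$. Wan [W] and Jurja–Ko [JK] obtained the same time under weaker assumptions. To my knowledge, the longest known time is due to Jurja and Widmayer [JW, Theorem 1.1]. They show that there are a norm $Y$ and an integer $N_0$ such that, if $\|U_0\|_{H^{N_0}}+\|U_0\|_Y\le\varepsilon\ll1$, then the solution exists up to a time $T\gtrsim\varepsilon^{-2}$ and
$$\|U(t)\|_{H^{N_0}}\lesssim\varepsilon,\qquad \|\nabla U(t)\|_{L^\infty}\lesssim\varepsilon t^{-1/2}\qquad(0<t\le T). \tag{1.2}$$
They pose the behaviour beyond $\varepsilon^{-2}$ as an open problem. A rotating analogue, again up to time $\varepsilon^{-2}$, is proved in [DMX]. Plane internal waves, which have infinite energy, are known to be linearly unstable [BMP], and nonlinearly unstable in a forced viscous setting [BFM].

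**New results.** Let $S=x\cdot\nabla$. For $0<\sigma\le1$ and $m\in\mathbb N\cup\{\infty\}$ set
$$\|f\|_{\sigma,m}=\sum_{|\alpha|+j\le m}\frac{\sigma^{|\alpha|+j}}{\alpha!\,j!}\|\partial^\alpha S^jf\|_{L^1},$$
$$\|U\|_{D^N_T}=\sup_{0\le t\le T}\Big(\|U\|_{H^N}+\langle t\rangle^{1/2}\|U\|_{W^{N,\infty}}+\langle t\rangle\|(u_1,\partial_2U)\|_{W^{N,\infty}}\Big).$$
Suppose $f$ is holomorphic and $O(\langle\operatorname{Re}x\rangle^{-3})$ in a region $|\operatorname{Im}x|<c\langle\operatorname{Re}x\rangle$. Then Cauchy's estimates for $(z,\zeta)\mapsto f(e^\zeta(x+z))$ give $\|f\|_{\sigma,\infty}<\infty$ for small $\sigma$. Polynomials times Gaussians are examples.

**Theorem A (almost global stability).** *Let $0<\sigma\le1$. There is $\varepsilon_0>0$ such that if $\|U_0\|_{\sigma,\infty}\le\varepsilon\le\varepsilon_0$, then (1.1) has a unique smooth solution up to time*
$$T=\exp(\varepsilon^{-1/12}),$$
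*and $\|U\|_{D^N_T}\le C_{N,\sigma}\,\varepsilon$ for every $N$.*

**Theorem B (finite regularity).** *For all $N\ge3$ and $A\ge1$ there are $m<\infty$ and $\varepsilon_0>0$ such that if $\|U_0\|_{1,m}\le\varepsilon\le\varepsilon_0$, then the solution exists up to $T=A\varepsilon^{-2}\log^2(1/\varepsilon)$, and $\|U\|_{D^N_T}\le C_N\varepsilon$.*

**Theorem C (optimality of Theorem B).** *For every $m<\infty$ there are $A$ and $\varepsilon_0>0$ with the following property. For each $\varepsilon\le\varepsilon_0$ there is a Schwartz datum with $\sum_{|\alpha|\le m}\|\langle x\rangle^m\partial^\alpha U_0\|_{L^\infty}\le\varepsilon$ whose solution satisfies $\|U(t)\|_{H^5}>1$ at some time $t\le A\varepsilon^{-2}\log^2(1/\varepsilon)$ in its interval of existence.*

Theorems A and B have the form of [JW, Theorem 1.1], with longer times and with different, $L^1$-based, norms $Y$. Theorem C shows that Theorem A needs a hypothesis of infinite order. Indeed, if $N_0\ge5$ and $Y$ is any norm continuous on the Schwartz class, then (1.2) fails beyond order $\varepsilon^{-2}\log^2(1/\varepsilon)$.

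The exponent $1/12$ is not optimized. We prove neither global existence nor blow-up.

**Method and credit.** The field $S$ and the null structure of (1.1) are central in [JW], which builds on [GPW]. We use them in physical space. The nonlinearity gains a factor $\langle x\rangle^{-1}$, as for Klainerman's null forms [K]. Combined with a weighted $L^2$ bound in the spirit of [KSS], this yields approximate solutions of arbitrary accuracy.

The remainder is controlled in isopycnal coordinates, using a shrinking radius of analyticity (compare [LO]) and a Kato-type local smoothing estimate (compare [KPV]).

The mechanism in Theorem C is parametric subharmonic instability [DJOV]. We capture it by geometric optics [FV, LH] and a bootstrap of Guo–Strauss type [GS].

We use the standard local theory (see [CN]): (1.1) is locally well posed in $H^N$ for $N\ge3$, and a solution continues while its $H^3$ norm stays bounded. We also use $W^{2,1}(\mathbb R^2)\subset L^2\cap L^\infty$. Throughout, $T\ge3$ and $L=\log T$.

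## 2. Linear estimates

Let $\mathbb P$ act as the Leray projection on the first two components and as the identity on the third. Then (1.1) reads
$$\partial_tU=\mathcal LU-\mathbb P(u\cdot\nabla U),\qquad \mathcal LU=\mathbb P(0,-\rho,u_2).$$
Write $\xi=|\xi|\mathbf e(\tau)$ with $\mathbf e(\tau)=(\cos\tau,\sin\tau)$, and put $\Lambda=\cos\tau$. The propagator is the Fourier multiplier
$$\mathcal G(t)=e^{t\mathcal L}\mathbb P=\sum_\pm e^{\pm it\Lambda}\Pi_\pm ,$$
where $\Pi_\pm$ is the orthogonal projection onto $\mathbb C(-\sin\tau,\cos\tau,\mp i)$.

Let $\Psi(t)f$ be the stream function of the velocity part of $\mathcal G(t)f$, with the convention $u=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi)$. The symbols of $\mathcal G$ and $\Psi$ are homogeneous of degrees $0$ and $-1$, so
$$S\mathcal G(t)=\mathcal G(t)S,\qquad S\Psi(t)=\Psi(t)(S+1). \tag{2.1}$$
Define
$$K(t,x)=\min\big\{(\langle t\rangle\langle x_1\rangle)^{-1/2},\ \langle x\rangle^{-3/4}\big\}.$$

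**Lemma 2.1.** *We have*
$$|\mathcal G(t)f|+|\Psi(t)f|\lesssim K(t)*\sum_{|\beta|\le3}|\partial^\beta f|,$$
$$\|(\mathcal G(t)f)_1\|_{L^\infty}+\|\partial_2\mathcal G(t)f\|_{L^\infty}\lesssim\langle t\rangle^{-1}\|f\|_{W^{4,1}}.$$

*Proof.* Localize to $|\xi|\sim1$ and integrate in $|\xi|$ first. The kernels become sums of integrals
$$G(t,x)=\int_0^{2\pi}e^{\pm it\cos\tau}a(\tau)\,\varphi(x\cdot\mathbf e(\tau))\,d\tau,$$
with $a$ smooth and periodic and $\varphi$ Schwartz. Taking absolute values gives $|G|\lesssim\langle x\rangle^{-1}$.

The function $x\cdot\mathbf e(\tau)$ is monotone on each of two arcs. Hence the supremum and the total variation of the amplitude are bounded uniformly in $x$. Van der Corput's lemma gives $|G|\lesssim\langle t\rangle^{-1/2}$, as in [DMX]. If $a$ contains a factor $\sin\tau$, one integration by parts gives $|G|\lesssim\langle t\rangle^{-1}$.

Now insert the identity
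$$x_1=(x\cdot\mathbf e(\tau))\cos\tau+(x_1\sin\tau-x_2\cos\tau)\sin\tau .$$
It gives $|x_1G|\lesssim\langle t\rangle^{-1/2}+|x|\langle t\rangle^{-1}$. Multiplying by $|G|\lesssim\min\{\langle t\rangle^{-1/2},\langle x\rangle^{-1}\}$, we get $\langle x_1\rangle|G|^2\lesssim\langle t\rangle^{-1}$. Thus $|G|\lesssim K$.

At dyadic frequency $\mu$ the kernels have the form $\mu^2G(t,\mu x)$ for $\mathcal G$, and $\mu G(t,\mu x)$ for $\Psi$. Moreover $K(t,\mu x)\le\max\{1,\mu^{-3/4}\}K(t,x)$. So the sum over $\mu\le1$ converges. For $\mu>1$ we gain $\mu^{-3}$ by putting three derivatives on $f$. This proves the first estimate.

The second estimate follows by the same summation. Indeed, the first row of $\Pi_\pm$ contains the factor $\sin\tau$, and so does $\xi_2=\sin\tau\,(\xi_1\cos\tau+\xi_2\sin\tau)$. ∎

A *source* is a pair $f=(f_0,F)$ with $f_0\in L^1$ and $F\in L^\infty(0,T;L^1)$. Put
$$[f]=\|f_0\|_{L^1}+L\sup_{0\le s\le T}\langle s\rangle\|F(s)\|_{L^1},$$
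$$\mathcal Uf(t)=\mathcal G(t)f_0+\int_0^t\mathcal G(t-s)F(s)\,ds,\qquad \mathcal Kf(t)=K(t)*|f_0|+\int_0^tK(t-s)*|F(s)|\,ds.$$
Define $[f]_{\sigma,m}$ like $\|\cdot\|_{\sigma,m}$, with $[\,\cdot\,]$ in place of the $L^1$ norm. For $0\le a\le1$ and $t\le T$,
$$\langle t\rangle^{-a}\|f_0\|_{L^1}+\int_0^t\langle t-s\rangle^{-a}\|F(s)\|_{L^1}\,ds\lesssim\langle t\rangle^{-a}[f]. \tag{2.2}$$
Lemma 2.1 and the $L^2$ boundedness of $\mathcal G$ therefore give
$$\|\mathcal Uf\|_{D^N_T}\lesssim_N\sum_{|\beta|\le N+4}[\partial^\beta f]. \tag{2.3}$$

**Lemma 2.2.** *For $t\le T$ we have $\|\langle x\rangle^{-1/2}\mathcal Kf(t)\|_{L^2}\lesssim L\langle t\rangle^{-1/2}[f]$. Moreover, there is a function $\gamma:\mathbb R\to[0,1]$, depending on $f$ but not on $t$, such that*
$$\|\gamma\|_{L^2}^2\lesssim L,\qquad \mathcal Kf(t,x)\lesssim[f]\langle t\rangle^{-1/2}\gamma(x_1).$$

*Proof.* For $t\le T$ we have $K\le\langle t\rangle^{-1/2}\gamma_0(x_1)$, where
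$$\gamma_0=\min\{\langle x_1\rangle^{-1/2},\langle T\rangle^{1/2}\langle x_1\rangle^{-3/4}\},\qquad\|\gamma_0\|_{L^2}^2\lesssim L.$$
Consider $\int\langle x\rangle^{-1}K(t,x-y)^2dx$. Using $\langle x\rangle\ge\langle x_2\rangle$, the region $|x-y|\le T^6$ contributes $O(L^2\langle t\rangle^{-1})$. The rest is at most
$$\|\langle x\rangle^{-1}\|_{L^3}\|\langle x\rangle^{-3/2}\|_{L^{3/2}(|x|>T^6)}\lesssim T^{-1}.$$
Both bounds are uniform in $y$. Minkowski's inequality and (2.2) give the first claim.

Let $d\nu=|f_0(y)|\,dy\,\delta_{s=0}+|F(s,y)|\,dy\,ds$ on $[0,T]\times\mathbb R^2$. This measure has mass $O([f])$. Let $\gamma(x_1)^2$ be the $\nu$-average of $\gamma_0(x_1-y_1)^2$. By Cauchy–Schwarz and (2.2),
$$\mathcal Kf(t,x)^2\le\int_{s\le t}\langle t-s\rangle^{-1}d\nu\cdot\int\gamma_0(x_1-y_1)^2d\nu\lesssim[f]^2\langle t\rangle^{-1}\gamma(x_1)^2.\qquad∎$$

## 3. Approximate solutions and Theorem B

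For sources $f,g$, let $u$ be the velocity part of $\mathcal Uf$ and let $V=\mathcal Ug$. Define the source $\mathcal B(f,g)=(0,-u\cdot\nabla V)$.

**Lemma 3.1.** *For $0<\delta<\sigma\le1$ and $4\le m\le\infty$,*
$$[\mathcal B(f,g)]_{\sigma-\delta,m-4}\le CL^3\delta^{-8}[f]_{\sigma,m}[g]_{\sigma,m},$$
*where $C$ is an absolute constant.*

*Proof.* With $u=\nabla^\perp\psi$, direct computation gives
$$x_1\,u\cdot\nabla V=S\psi\,\partial_2V-\partial_2\psi\,SV,\qquad x_2\,u\cdot\nabla V=\partial_1\psi\,SV-S\psi\,\partial_1V.$$
Hence
$$|u\cdot\nabla V|\lesssim\langle x\rangle^{-1}(|u|+|S\psi|)(|\nabla V|+|SV|).$$
Apply Cauchy–Schwarz, (2.1), and Lemmas 2.1 and 2.2. This gives $\|u\cdot\nabla V\|_{L^1}\lesssim L^2\langle t\rangle^{-1}[f]_{1,4}[g]_{1,4}$, that is,
$$[\mathcal B(f,g)]\lesssim L^3[f]_{1,4}[g]_{1,4}. \tag{3.1}$$

Since $\mathcal U$ commutes with $\partial$ and $S$,
$$\partial^\alpha(S+1)^j\mathcal B(f,g)=\sum_{\beta,l}\binom\alpha\beta\binom jl\mathcal B(\partial^\beta S^lf,\partial^{\alpha-\beta}S^{j-l}g).$$
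Replacing $S$ by $S+1$ changes the norms by a factor of at most $e$. By (3.1), it remains to show
$$\sum_{|\alpha|+j\le m-4}\frac{(\sigma-\delta)^{|\alpha|+j}}{\alpha!\,j!}[\partial^\alpha S^jf]_{1,4}\lesssim\delta^{-4}[f]_{\sigma,m}.$$
Reorder the derivatives using $S\partial^\alpha=\partial^\alpha(S-|\alpha|)$, and put $k=|\alpha|+j$. The ratio of each resulting coefficient to the corresponding weight in $[f]_{\sigma,m}$ is at most $C\sigma^{-4}(k+4)^4(1-\delta/\sigma)^k\lesssim\delta^{-4}$. Each term of $[f]_{\sigma,m}$ occurs a bounded number of times. ∎

Suppose $\|U_0\|_{\sigma,m}\le\varepsilon$. Define
$$f^{-1}=0,\qquad f^0=(U_0,0),\qquad f^{k+1}=f^0+\mathcal B(f^k,f^k),$$
and write $f^k=(U_0,F^k)$. Fix $n\ge1$ with $m\ge4(n+1)$. Set $\delta=\sigma/(2n+2)$ and assume
$$q:=4C\varepsilon L^3\delta^{-8}\le e^{-1}.$$
We have
$$f^{k+1}-f^k=\mathcal B(f^k-f^{k-1},f^k)+\mathcal B(f^{k-1},f^k-f^{k-1}).$$
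Lemma 3.1 and induction give $[f^k-f^{k-1}]_{\sigma-k\delta,m-4k}\le\varepsilon q^k$ and $[f^k]_{\sigma-k\delta,m-4k}\le2\varepsilon$. In particular, with $m'=m-4(n+1)$,
$$[f^k-f^{k-1}]_{\sigma/2,m'}\le\varepsilon q^k,\qquad[f^k]_{\sigma/2,m'}\le2\varepsilon\qquad(0\le k\le n+1). \tag{3.2}$$

In the rest of this section and in Section 4 we write
$$U^a=(u,\rho)=\mathcal Uf^n,\qquad E=F^{n+1}-F^n.$$
Then $U^a+R$, with $R=(v,r)$, solves (1.1) with datum $U_0$ if and only if
$$\partial_tR=\mathcal LR-\mathbb P\big((u+v)\cdot\nabla R+v\cdot\nabla U^a-E\big),\qquad R(0)=0. \tag{3.3}$$

**Proof of Theorem B.** Take $\sigma=1$ and $m=4(n+1)+N+8$, with $n$ chosen below. For small $\varepsilon$ we have $q\le\varepsilon^{1/2}$. By (2.3) and (3.2), $\|U^a\|_{D_T^{N+4}}\lesssim_N\varepsilon$. The standard energy estimate for (3.3) gives
$$\tfrac d{dt}\|R\|_{H^{N+3}}\le C_N\big(\varepsilon\langle t\rangle^{-1/2}+\|R\|_{H^{N+3}}\big)\|R\|_{H^{N+3}}+C_N\varepsilon q^{n+1},$$
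with $C_N$ independent of $n$. As long as $\|R\|_{H^{N+3}}\le\varepsilon/T$, Gronwall's lemma yields
$$\|R\|_{H^{N+3}}\lesssim_NT\varepsilon^{1+n/2-2C_N\sqrt A}.$$
For $n\ge4C_N\sqrt A+10$ this is $o(\varepsilon/T)$, so the bootstrap closes on $[0,T]$. Finally, $\|R\|_{D^N_T}\lesssim T\sup_t\|R\|_{H^{N+3}}\le\varepsilon$. ∎

## 4. Proof of Theorem A

Constants in this section may depend on $\sigma$. By (2.3), Theorem A follows from the next statement, which we also need in Section 5.

**Proposition 4.1.** *Let $\|U_0\|_{\sigma,\infty}\le\varepsilon\le\varepsilon_0(\sigma)$ and $\varepsilon^{-1}\le T\le\exp(\varepsilon^{-1/12})$. Then the solution exists on $[0,T]$, and for all $N$,*
$$\|U-\mathcal Uf^k\|_{D^N_T}\lesssim_N\varepsilon(\varepsilon L^{11})^{k+1},\qquad k=0,1.$$

Take $m=\infty$ and $n=\lceil5L\rceil$. Then $q\lesssim\varepsilon L^{11}\le\varepsilon^{1/12}$, so $q\le e^{-1}$ and $q^n\le T^{-5}$. By (2.3) and (3.2), it suffices to solve (3.3) on $[0,T]$ with
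$$\sup_{t\le T}\|R\|_{H^N}\lesssim_N\varepsilon T^{-3}\quad\text{for all }N. \tag{4.1}$$

### 4.1. Isopycnal coordinates

By (3.2), the functions $U^a$, $F^n$ and $E$ extend holomorphically through their Taylor series. For real $x$, complex $z$ with $|z_1|,|z_2|\le\sigma/4$, and $|\beta|\le3$, we have
$$\begin{gathered}|\partial^\beta U^a(t,x+z)|\lesssim\varepsilon\langle t\rangle^{-1/2}\gamma(x_1),\qquad|\partial^\beta(u_1,\partial_2U^a,F^n)(t,x+z)|\lesssim\varepsilon\langle t\rangle^{-1},\\ \big\|\sup_z|\partial^\beta E(t,\cdot+z)|\big\|_{L^2}\lesssim\varepsilon T^{-5}.\end{gathered} \tag{4.2}$$
To see this, apply Lemma 2.1 with (2.2), or Sobolev embedding, to each Taylor coefficient. The function $\gamma$ is given by Lemma 2.2 for the source
$$\sum_\alpha\frac{(\sigma/4)^{|\alpha|}}{\alpha!}\sum_{|\beta|\le6}|\partial^{\alpha+\beta}f^n|,$$
whose norm $[\,\cdot\,]$ is $O(\varepsilon)$.

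Set $h(t,y)=\rho(t,y)$, $h_j=\partial_jh$ and $\Phi(y)=(y_1,y_2+h)$. For any function $g$ write $\tilde g=g\circ\Phi$. Let
$$J=1+h_2,\qquad M=\begin{pmatrix}J&0\\-h_1&1\end{pmatrix},\qquad W=(w,b)=(M\tilde v,\tilde r).$$
The chain rule gives
$$\widetilde{\nabla g}=J^{-1}M^{\mathsf T}\nabla\tilde g,\qquad\operatorname{div}w=J\,\widetilde{\operatorname{div}v}.$$
It also turns $\partial_t+(u+v)\cdot\nabla$ into $\tilde D=\partial_t+c\cdot\nabla$, where
$$c=c^0+J^{-1}w,\qquad c^0=\big(\tilde u_1,\ J^{-1}(\tilde u_2-\partial_th-h_1\tilde u_1)\big).$$
Let $\pi$ be the pressure of (3.3) composed with $\Phi$. A prime denotes the first two components of a vector. Since $Me_2=e_2$, equation (3.3) is equivalent to
$$\partial_tw+\nabla\pi+be_2=H',\qquad\partial_tb-w_2=H_3,\qquad\operatorname{div}w=0,\qquad W(0)=0, \tag{4.3}$$
where
$$\begin{aligned}H'={}&-c\cdot\nabla w+J^{-1}w_1(\tilde Dh_2,-\tilde Dh_1)-J^{-1}M(w\cdot\nabla)\tilde u\\&+(I-J^{-1}MM^{\mathsf T})\nabla\pi+M\tilde E',\\ H_3={}&-c\cdot\nabla b-J^{-1}w\cdot\nabla\tilde\rho+J^{-1}h_1w_1+\tilde E_3.\end{aligned} \tag{4.4}$$

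For a given $H$, the solution of (4.3) is
$$W=\int_0^t\mathcal G(t-s)H(s)\,ds,\qquad\nabla\pi=(I-\mathbb P)H'-\nabla\partial_2\Delta^{-1}b.$$
Substituting these expressions, the right side of (4.4) defines a map $\mathcal T(H)$. We look for a fixed point of $\mathcal T$.

Consider coefficients that are holomorphic on the tube $|\operatorname{Im}y_j|\le\sigma/8$. We call such a coefficient

- *bounded* if it and its gradient are $O(1)$;
- *slow* if they are $O\big(\varepsilon\langle t\rangle^{-1/2}\gamma(\operatorname{Re}y_1)+\varepsilon\langle t\rangle^{-1}\big)$;
- *fast* if they are $O(\varepsilon\langle t\rangle^{-1})$.

On the tube, $\Phi(y)=\operatorname{Re}y+z$ with $|z_j|<\sigma/4$. So (4.2) applies to compositions with $\Phi$.

We have $\partial_th=u_2+F^n_3$. Hence $\nabla h$, $\nabla^2h$, $\partial_t\nabla h$, $\partial_1\tilde U^a$ and $I-J^{-1}MM^{\mathsf T}$ are slow. The functions $\tilde u_1$ and $\partial_2\tilde U^a=J\,\widetilde{\partial_2U^a}$ are fast, and so is
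$$\tilde u_2-\partial_th=h\int_0^1(\partial_2u_2)(y_1,y_2+sh)\,ds-F_3^n.$$
Thus $c^0$ is fast, which is the purpose of the change of variables.

Put $Z=(w_1,\nabla\partial_2\Delta^{-1}b)$. By inspection of (4.4), $\mathcal T(H)$ is a finite sum of terms of the following five types:

1. fast $\times\ \partial^{\le1}W$;
2. slow $\times\ Z$;
3. slow $\times\ (I-\mathbb P)H'$;
4. bounded $\times\ W\,\partial^{\le1}W$;
5. bounded $\times\ \tilde E$.

### 4.2. Local smoothing

**Lemma 4.2.** *For every constant $\kappa>0$ and every function $V(t,y)$ on $\mathbb R^{1+2}$,*
$$\sup_{y_1}\big\||D_2||D|^{-1}V\big\|^2_{L^2_{t,y_2}}\lesssim\kappa\|\nabla V\|_{L^2_{t,y}}^2+\kappa^{-1}\|(\partial_t\mp i\Lambda)V\|^2_{L^2_{t,y}}.$$

*Proof.* Use Plancherel in $(t,y_2)$ and Cauchy–Schwarz in $\xi_1$. It then suffices to bound, uniformly in $\nu\in\mathbb R$ and $\xi_2\ne0$, the integral
$$\int\frac{\kappa\,\xi_2^2|\xi|^{-2}}{\kappa^2|\xi|^2+(\nu-\Lambda)^2}\,d\xi_1=\int_{-1}^1\frac{a(\Lambda)\,d\Lambda}{a(\Lambda)^2+(\nu-\Lambda)^2},\qquad a(\Lambda)=\frac{\kappa|\xi_2|}{\sqrt{1-\Lambda^2}}.$$
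Here we used $d\Lambda=\xi_2^2|\xi|^{-3}d\xi_1$.

Split $(-1,1)$ into the intervals on which $l\le1-|\Lambda|\le2l$, with $l$ dyadic. On such an interval $a\sim a_l:=\kappa|\xi_2|l^{-1/2}$, so it contributes $O(1)$. All but $O(1)$ of the intervals lie at distance at least $l/4$ from $\nu$. Each of those contributes $O(\min\{a_l/l,\ l/a_l\})$, and these bounds sum geometrically. ∎

Set
$$\varsigma(t)=\tfrac\sigma8(1+t)^{-1/L},\qquad\kappa(t)=-\varsigma'(t),\qquad d(\xi)=1+|\xi_1|+|\xi_2|.$$
For $t\le8T$ we have $\varsigma\sim1$ and $\kappa\sim(L\langle t\rangle)^{-1}$. Define
$$\|g\|_{(t,a)}=\|d^ae^{\varsigma(t)d}\hat g\|_{L^2},\qquad\|H\|_{\mathcal N}^2=\int_0^T\kappa^{-1}\|H(t)\|_{(t,1)}^2\,dt.$$
For $\eta\in\{\pm1\}^2$ let $g^\eta=g(\cdot+i\varsigma(t)\eta)$, so that $\widehat{g^\eta}=e^{-\varsigma\eta\cdot\xi}\hat g$. Plancherel and the Paley–Wiener theorem give
$$\|g\|_{(t,a)}\sim\sum_\eta\|g^\eta\|_{H^a},\qquad(g_1g_2)^\eta=g_1^\eta g_2^\eta. \tag{4.5}$$

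**Lemma 4.3.** *Extend $H$ by zero for $t>T$. The solution of (4.3) satisfies*
$$\sup_t\|W\|^2_{(t,3/2)}+\int_0^\infty\kappa\|W\|_{(t,2)}^2dt\lesssim\|H\|_{\mathcal N}^2, \tag{4.6}$$
$$\sup_{y_1}\int_0^T\!\!\int|\partial^\beta Z^\eta|^2\,dy_2\,dt\lesssim L^2\|H\|_{\mathcal N}^2\qquad(|\beta|\le1). \tag{4.7}$$

*Proof.* The operator $\mathcal L$ is skew-adjoint on divergence-free fields, frequency by frequency. Hence
$$\tfrac12\tfrac d{dt}\|W\|^2_{(t,3/2)}+\kappa\|W\|_{(t,2)}^2\le\|H\|_{(t,1)}\|W\|_{(t,2)},$$
which gives (4.6).

Let $V_\pm=\partial^\beta\Pi_\pm W^\eta$, extended by zero for $t<0$. Then
$$(\partial_t\mp i\Lambda)V_\pm=\partial^\beta\Pi_\pm(H^\eta+\kappa\,\eta\cdot D\,W^\eta).$$
By (4.6),
$$\int\Big(\kappa\|V_\pm\|_{H^1}^2+\kappa^{-1}\|(\partial_t\mp i\Lambda)V_\pm\|_{L^2}^2\Big)dt\lesssim\|H\|_{\mathcal N}^2.$$
Choose cutoffs $\chi_j(t)$, with $1\le2^j\le4T$, such that $\sum\chi_j^2=1$ on $[0,T]$. We take $\chi_j$ supported in $2^{j-1}\le1+t\le2^{j+1}$, with $|\chi_j'|\lesssim2^{-j}$.

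Apply Lemma 4.2 to $\chi_jV_\pm$ with the constant $\kappa_j=(L2^j)^{-1}$, and sum in $j$. The cutoff error costs $\kappa_j^{-1}|\chi_j'|^2\lesssim L^2\kappa_j$. Finally, $\partial^\beta Z^\eta$ is a sum of time-independent multipliers of size $O(|\xi_2|/|\xi|)$ applied to $V_\pm$. This gives (4.7). ∎

### 4.3. The fixed point

We estimate the five types of terms in $\mathcal N$, using (4.5).

1. The squared norm is $\lesssim\int_0^T\kappa^{-1}\varepsilon^2\langle t\rangle^{-2}\|W\|^2_{(t,2)}dt\lesssim\varepsilon^2L^2\|H\|_{\mathcal N}^2$, by (4.6).
2. The part $\varepsilon\langle t\rangle^{-1}$ of the coefficient bound is treated as in type 1. By (4.7), the other part contributes to the squared norm at most a constant times
$$\varepsilon^2L\sum_{\eta,\,|\beta|\le1}\int\gamma(y_1)^2\int_0^T\!\!\int|\partial^\beta Z^\eta|^2\,dy_2\,dt\,dy_1\lesssim\varepsilon^2L^4\|H\|^2_{\mathcal N}.$$
3. The norm is $\lesssim\varepsilon\|H\|_{\mathcal N}$.
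4. We have $H^{3/2}\cdot H^1\subset H^1$ and $\kappa^{-1}\lesssim LT$. By (4.6), these terms are given by bilinear maps on $\mathcal N$ of norm $\lesssim LT$.
5. By (4.2), the norm is $\lesssim\varepsilon L^{1/2}T^{-4}$.

Types 1–3 are linear in $H$, and $\varepsilon L^2\le\varepsilon^{5/6}$. So for small $\varepsilon$, the map $\mathcal T$ is a contraction on the set of real $H$ with $\|H\|_{\mathcal N}\le\varepsilon T^{-3}$.

By (4.6), the fixed point satisfies $W\in C([0,T];H^N)$ with norm $\lesssim_N\varepsilon T^{-3}$, for every $N$. The map $\Phi$ is a diffeomorphism, and all derivatives of $\Phi^{\pm1}$ are bounded uniformly in $t$. Hence $R=(M^{-1}w,b)\circ\Phi^{-1}$ solves (3.3) and satisfies (4.1). Uniqueness follows from the local theory. This proves Proposition 4.1 and Theorem A. ∎

## 5. Proof of Theorem C

It suffices to construct data of size $C_m\varepsilon$, since we may then rename $\varepsilon$ and enlarge $A$. Put
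$$c_0=2\sqrt{2/\pi},\qquad\mu=\tfrac{3\sqrt3}8>\tfrac58,\qquad\theta(t)=c_0\varepsilon(\sqrt{1+t}-1).$$
Let $T=A\varepsilon^{-2}\log^2(1/\varepsilon)$, where $A$ is fixed so that
$$(\mu-\tfrac58)c_0\sqrt A\ge8m+11. \tag{5.1}$$
Then $e^{\theta(T)}\sim\varepsilon^{-c_0\sqrt A}$, which is bounded by a fixed power of $T$.

Constants in this section are independent of $\varepsilon$, and we let $\varepsilon\to0$. We write $\mathfrak n(t)$ for any function with $\int_0^T|\mathfrak n|\,dt=o(1)$. Examples are $\varepsilon\langle t\rangle^{-9/16}$, $\varepsilon^{3/2}\langle t\rangle^{-1/2}$ and $\varepsilon^{5/2}$.

### Step 1. The background wave

Let $\bar U=(\bar u,\bar\rho)$ be the solution with datum $\varepsilon(0,0,x_1e^{-|x|^2/2})$. Write $\mathcal Uf^0=\varepsilon U^{\rm lin}$ and $U^{(2)}=\mathcal U\mathcal B(f^0,f^0)$. Since $L\sim\log(1/\varepsilon)$, Proposition 4.1 gives, in every $D^N_T$,
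$$\bar U=O(\varepsilon),\qquad\bar U-\varepsilon U^{\rm lin}=O(\varepsilon^{1.9}),\qquad\bar U-\varepsilon U^{\rm lin}-U^{(2)}=O(\varepsilon^{2.8}). \tag{5.2}$$

The linear solution is
$$\hat\rho^{\rm lin}=\cos(t\cos\tau)\hat\rho_0,\qquad\hat u^{\rm lin}=\sin(t\cos\tau)(\sin\tau,-\cos\tau)\hat\rho_0,$$
where $\hat\rho_0=-2\pi i\xi_1e^{-|\xi|^2/2}$. In terms of the Bessel function $J_0$,
$$(\partial_1\rho^{\rm lin},\partial_1u_2^{\rm lin})=-\frac12\sum_\pm\int_0^\infty(\partial_t^2,\partial_t^3)J_0(|te_1\pm sx|)\,s^3e^{-s^2/2}\,ds,$$
and $\int_0^\infty s^3e^{-s^2/2}ds=2$. The classical asymptotics $J_0(s)=\sqrt{2/(\pi s)}\cos(s-\frac\pi4)+O(s^{-3/2})$ may be differentiated. For $z\in\mathbb R^2$ they give
$$|(\partial_{z_1}^2,\partial_{z_1}^3)J_0(|z|)|\le\sqrt{2/(\pi|z|)}+O(|z|^{-3/2}).$$

Let $t\ge1$. If $|x|\le t^{3/4}$, discard the exponentially small part $s>t^{1/8}$ of the integral. This gives $|(\partial_1\rho^{\rm lin},\partial_1u^{\rm lin}_2)|\le c_0t^{-1/2}+O(t^{-5/8})$. If $|x|\ge t^{3/4}$, Lemma 2.1 gives the bound $O(t^{-9/16})$. Together with (5.2), we obtain
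$$\sup_x|(\partial_1\bar\rho,\partial_1\bar u_2)|\le2\dot\theta+\mathfrak n,\qquad\partial_1\bar\rho(t,0)=2\dot\theta\cos(t-\tfrac\pi4)+\mathfrak n. \tag{5.3}$$
All other entries of $\nabla\bar U$ are $O(\varepsilon\langle t\rangle^{-1})$.

Consider the linearized equation for $R=(v,r)$ with a forcing $G$:
$$\partial_tR=\mathcal LR-\mathbb P(\bar u\cdot\nabla R+v\cdot\nabla\bar U)+\mathbb PG. \tag{5.4}$$
Since $|v_1||(v_2,r)|\le\frac12|R|^2$, (5.3) gives $|(v\cdot\nabla\bar U)\cdot R|\le(\dot\theta+\mathfrak n)|R|^2$. So if $R(0)=0$,
$$\|R(t)\|_{L^2}\le2\int_0^te^{\theta(t)-\theta(s)}\|\mathbb PG(s)\|_{L^2}\,ds. \tag{5.5}$$

### Step 2. The flow and the wave vector

Let $X(t,y)$ be the flow of $\bar u$, and let $D_t=\partial_t+\bar u\cdot\nabla$. Put $B=(\partial_j\bar u_i)_{ij}$ and $\mathsf N=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$. Differentiating the density equation gives
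$$D_t\partial_j\bar\rho=B_{2j}+O(\varepsilon^2\langle t\rangle^{-3/2}). \tag{5.6}$$
We have $B=B_{21}\mathsf N+O(\varepsilon\langle t\rangle^{-1})$ and $\mathsf N^2=0$. Therefore, along trajectories,
$$\partial_t\big[(I-\partial_1\bar\rho\,\mathsf N)\nabla X\big]=O(\varepsilon\langle t\rangle^{-1})\nabla X.$$
Hence $\nabla X=I+O(\varepsilon L)$. Differentiating the flow equation and using Duhamel's formula, we get by induction
$$|\partial_y^\alpha\nabla X|\lesssim_\alpha T^{|\alpha|}. \tag{5.7}$$

The datum is invariant under the symmetry $U(x)\mapsto-U(-x)$ of (1.1), so $X(t,0)=0$. The symmetry $U\mapsto(-u_1,u_2,\rho)(-x_1,x_2)$ changes the sign of the datum, so it fixes the quadratic term $U^{(2)}$. Thus $u_1^{(2)}$ is odd in $x_1$, and $\partial_2u^{(2)}_1(t,0)=0$. By (5.2) and the formula for $\hat u^{\rm lin}$,
$$B_{12}(t,0)=\varepsilon\dot\ell(t)+O(\varepsilon^{2.8}\langle t\rangle^{-1}),\qquad\ell(t)=-\frac1\pi\int_0^{2\pi}\sin^2\tau\cos(t\cos\tau)\,d\tau=O(\langle t\rangle^{-1}).$$

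Put
$$p_j=\partial_j\bar\rho(t,0),\qquad Q=\begin{pmatrix}-p_2&\varepsilon\ell\\p_1&p_2\end{pmatrix}.$$
By (5.6), $\operatorname{tr}B=0$ and $\mathsf N^2=0$, we have at the origin
$$|B-\dot Q|+|BQ|\lesssim\varepsilon^2\langle t\rangle^{-3/2}+\varepsilon^{2.8}\langle t\rangle^{-1}.$$

Let $\phi$ solve $D_t\phi=0$ with $\phi(0,x)=k^0\cdot x$, and set $k=\nabla\phi$. At the origin $\dot k=-B^{\mathsf T}k$, so
$$\tfrac d{dt}\big[(I+Q^{\mathsf T})k\big]=(\dot Q-B-BQ)^{\mathsf T}k.$$
Choose $k^0$ so that $(I+Q^{\mathsf T})k=(\frac12,\frac{\sqrt3}2)$ at $(T,0)$. Since $k\circ X=(\nabla X)^{-\mathsf T}k^0$, we have $|k|=1+o(1)$ everywhere. Integrating backwards from $T$ gives
$$k(t,0)=\big(\tfrac12-\tfrac{\sqrt3}2p_1,\ \tfrac{\sqrt3}2\big)+\mathfrak n. \tag{5.8}$$

### Step 3. Parametric resonance

Consider the system
$$D_t(|k|^2a)=-k_1b,\qquad D_tb=(k_1+k_2\partial_1\bar\rho-k_1\partial_2\bar\rho)\,a. \tag{5.9}$$
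The logarithmic derivative of $|k|^2a^2+b^2$ is $O(|\nabla\bar U|)$. So along every trajectory the propagator of (5.9) is $O(e^{C_0(\theta(t)-\theta(s))})$, for a fixed constant $C_0$.

At the origin, put $\zeta=|k|^2a+ib$ for real $a,b$. By (5.8), $|k|^2=1-\frac{\sqrt3}2p_1+\mathfrak n$, and therefore
$$\dot\zeta=\tfrac i2\zeta+\tfrac{i\sqrt3}8p_1(3\bar\zeta-\zeta)+O(|\mathfrak n||\zeta|).$$
Write $\zeta=e^{i(t-\pi/4)/2}\zeta_1$ and insert (5.3). This gives
$$\dot\zeta_1=i\mu\dot\theta\,\bar\zeta_1+\dot\theta P(t)\zeta_1+O(|\mathfrak n||\zeta_1|),$$
where $P(t)$ is real-linear and $2\pi$-periodic with mean zero.

Let $P_1$ be a periodic primitive of $P$, and set $\zeta_2=(I-\dot\theta P_1)\zeta_1$. Both $\dot\theta^2$ and $\ddot\theta$ are of type $\mathfrak n$, so
$$\dot\zeta_2=i\mu\dot\theta\,\bar\zeta_2+O(|\mathfrak n||\zeta_2|).$$
Without the error term, this equation has the solution $e^{i\pi/4}e^{\mu\theta}$, and its propagator has norm $e^{\mu(\theta(t)-\theta(s))}$. By Duhamel's formula and Gronwall's lemma, the error changes that solution by $o(e^{\mu\theta})$. So there is a real initial vector $\mathbf a_*=O(1)$ for which the solution of (5.9) satisfies
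$$|(a,b)(T,0)|\gtrsim e^{\mu\theta(T)}. \tag{5.10}$$

### Step 4. Geometric optics

Let $\lambda\in[T^4,2T^4]$, $z=(i\lambda)^{-1}$ and $\nabla_z=k+z\nabla$. Set
$$R^\sharp=\big(\nabla^\perp(ze^{i\lambda\phi}a),\ e^{i\lambda\phi}b\big)=e^{i\lambda\phi}(\nabla_z^\perp a,\ b),$$
where $(a,b)=\sum_{j=0}^nz^j\mathbf a_j$. Let $\bar\omega=\operatorname{curl}\bar u$. The residuals of $R^\sharp$ in the linearized vorticity and density equations are
$$z^{-1}e^{i\lambda\phi}\big[D_t(\nabla_z\cdot\nabla_za)+z\nabla_z^\perp a\cdot\nabla\bar\omega+(k_1+z\partial_1)b\big],$$
$$e^{i\lambda\phi}\big[D_tb+\nabla_z^\perp a\cdot(\nabla\bar\rho-e_2)\big].$$

We require the coefficients of $z^0,\dots,z^n$ in both brackets to vanish. Then $\mathbf a_0$ solves (5.9), and $\mathbf a_j$ solves (5.9) with a forcing $g_j$ determined by $\mathbf a_{j-1}$ and $\mathbf a_{j-2}$. Take $\mathbf a_0(0)=\chi\mathbf a_*$, where $\chi\in C_c^\infty(|x|<1)$ and $\chi(0)=1$. Take $\mathbf a_j(0)=0$ for $j\ge1$. The $\mathbf a_j$ are independent of $\lambda$ and supported in $|x|\le2$.

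To estimate them we use the Lagrangian variable $y$, in which $D_t=\partial_t$. Say that $F$ has *order* $\nu$ if
$$|\partial_y^\alpha F|+|\partial_y^\alpha\partial_tF|\lesssim_\alpha T^{\nu+2|\alpha|}e^{C_0\theta(t)}\quad\text{for all }\alpha.$$
By (5.7), the $\partial^\alpha_y$ derivatives of $(\nabla X)^{\pm1}$, of $k$, and of their first time derivatives are $O(T^{|\alpha|})$. The same holds for $(\partial^\beta\bar U)\circ X$. So multiplication by $k$ preserves the order, and $\nabla_x$ raises it by at most $2$.

We claim that $\mathbf a_j$ has order $3j$. Each factor $z$ in the brackets carries at most one $\nabla_x$. Hence, if the claim holds for smaller indices,
$$|\partial_y^\alpha g_j|\lesssim T^{3j-1+2|\alpha|}e^{C_0\theta}.$$
Now differentiate the equation for $\mathbf a_j$ and induct on $|\alpha|$. The terms in which a derivative falls on a coefficient obey the same bound. Duhamel's formula costs one factor $T$, and the equation then bounds the time derivative. This proves the claim.

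The residuals are therefore $O(T^{2-n}e^{C_0\theta(T)})$. The vorticity residual is a curl supported in $|x|\le2$. It thus has mean zero, and its $\dot H^{-1}$ norm is controlled by its $L^2$ norm. Fixing $n=n(A)$ large, we find that $R^\sharp$ solves (5.4) with a forcing $G^\sharp$ such that
$$\|\mathbb PG^\sharp\|_{L^2}\le T^{-2}e^{-\theta(T)}. \tag{5.11}$$

The claim also gives $\|R^\sharp\|_{H^N}\lesssim_N\lambda^Ne^{C_0\theta(T)}$ for all $N$. For $|\xi|\le T$ we have $|\lambda k-\xi|\ge\lambda/2$. So each integration by parts in $\widehat{R^\sharp}(\xi)$ gains $T^2/\lambda\le T^{-2}$. Consequently, with $P_{\le T}$ the projection onto $|\xi|\le T$,
$$\|P_{\le T}R^\sharp(t)\|_{L^2}\le1. \tag{5.12}$$

Since $\phi(T,0)=0$, the value $R^\sharp(T,0)$ is a polynomial of degree at most $n+1$ in $T^4/\lambda\in[\frac12,1]$. By (5.10), its constant term has size $\gtrsim e^{\mu\theta(T)}$. All norms on such polynomials are equivalent, so we can choose $\lambda$ with $|R^\sharp(T,0)|\gtrsim e^{\mu\theta(T)}$. We replace $R^\sharp$ by its real or imaginary part, keeping this lower bound.

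Splitting frequencies at $T^5$ gives $\|F\|_{L^\infty}\lesssim T^5\|F\|_{L^2}+T^{5-5N}\|F\|_{H^N}$. Taking $N$ large, we conclude that
$$\|R^\sharp(T)\|_{L^2}\gtrsim T^{-5}e^{\mu\theta(T)}. \tag{5.13}$$

### Step 5. Nonlinear instability

Let $t_1\in[0,T]$ maximize $\|R^\sharp(t)\|_{L^2}e^{-5\theta(t)/8}$, and call the maximum $M_*$. By (5.1) and (5.13), $M_*\ge\max\{4,T^{4m}\}$ for small $\varepsilon$. Put
$$\delta=\frac{\varepsilon^4}{\|R^\sharp(t_1)\|_{L^2}},\qquad\Theta(t)=\varepsilon^4e^{-\frac58(\theta(t_1)-\theta(t))}.$$
Then $\delta\le\varepsilon^4/M_*$. On $[0,t_1]$ we have $\delta\|R^\sharp(t)\|_{L^2}\le\Theta(t)$ and $\delta\le\Theta(t)$.

Let $U$ solve (1.1) with the Schwartz datum $\bar U(0)+\delta R^\sharp(0)$. The second summand is supported in the unit ball and has $C^m$ norm $O(\delta\lambda^m)=O(\varepsilon^4)$. So the datum has size $O(\varepsilon)$ in the norm of the theorem.

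Suppose, for a contradiction, that $\|U(t)\|_{H^5}\le1$ at all times $t\le T$ of existence. Then $U$ exists on $[0,T]$, and $R=U-\bar U=(v,r)$ satisfies $\|R\|_{H^5}\le2$. The Gagliardo–Nirenberg inequality gives
$$\|v\cdot\nabla R\|_{L^2}\le\|R\|_{L^2}\|\nabla R\|_{L^\infty}\lesssim\|R\|_{L^2}^{8/5}.$$

The difference $R-\delta R^\sharp$ solves (5.4) with zero datum and forcing $-v\cdot\nabla R-\delta G^\sharp$. For $t\le t_1$, and as long as $\|R\|_{L^2}\le2\Theta$, (5.5) and (5.11) give
$$\|(R-\delta R^\sharp)(t)\|_{L^2}\lesssim\int_0^te^{\theta(t)-\theta(s)}\Theta(s)^{8/5}ds+\frac\delta T\le\big(T\varepsilon^{12/5}+T^{-1}\big)\Theta(t)=o(1)\,\Theta(t).$$
By continuity this bound holds up to $t_1$, where it reads $\|(R-\delta R^\sharp)(t_1)\|_{L^2}=o(\varepsilon^4)$.

Now $\delta\|R^\sharp(t_1)\|_{L^2}=\varepsilon^4$, while (5.12) gives $\delta\|P_{\le T}R^\sharp(t_1)\|_{L^2}\le\varepsilon^4/4$. Hence
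$$\|R(t_1)\|_{H^5}\gtrsim T^5\|(I-P_{\le T})R(t_1)\|_{L^2}\ge\tfrac12T^5\varepsilon^4\to\infty.$$
This contradicts $\|R\|_{H^5}\le2$ and proves Theorem C. ∎
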